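\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\ZZ}{{\bf Z}}
\newcommand{\RR}{{\bf R}}
\newcommand{\FF}{{\bf F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\val}{{\rm val}}
\newcommand{\soc}{{\rm soc}}

\begin{document}

\title{A Min-Max Formula for Weighted Linear Matroid Parity:\\
Discrete Convex Duality beyond Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Fenchel-type duality of discrete convex analysis yields min-max formulas for
separable convex minimization, and hence for decreasing minimization, on an
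M-convex set and on the intersection of two M-convex sets.
We consider the corresponding question for matroid parity, the common
generalization of matroid intersection and non-bipartite matching.
For linear matroids, Lov\'asz (1980) found a min-max formula for the maximum
cardinality, and Iwata and Kobayashi (2017) found a polynomial algorithm for the
maximum weight. A weighted counterpart of Lov\'asz's formula, and with it a
linear description of the matroid parity polytope, has been missing.

We prove such a formula over every field. The dual consists of a weighted flag of
subspaces and a tree of odd-dimensional subspaces. Its objective function has the
same form as in Edmonds' theorem on weighted matchings, and its multipliers are
integral. The formula holds, more generally, for valuated matroids represented
over a discretely valued field. The proof is short and self-contained.

As a consequence we obtain a complete linear description of the linear matroid
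parity polytope. We show that its facets can have exponentially large
coefficients, already for graphic matroids. We also derive a Fenchel-type formula
for separable convex minimization under parity constraints, which includes
square-sum minimization and decreasing minimization.
\end{abstract}

{\bf Keywords}: \
decreasing minimization, discrete convex analysis, Fenchel-type min-max formula,
matroid parity polytope, valuated matroid.

\section{Introduction}
\label{SCintro}

We are concerned with min-max formulas for discrete optimization under parity
constraints. Frank and Murota \cite{FM} investigated decreasing minimization,
which asks for an integral vector whose largest component is smallest possible,
subject to this its second largest component is smallest possible, and so on.
They treated it as separable convex minimization and obtained min-max formulas
from the Fenchel-type duality of discrete convex analysis \cite{Mdca}. One of
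their aims was to carry this approach from M-convex sets to other discrete
structures. The structures they reached, namely intersections of two M-convex
sets, network flows and submodular flows, all belong to the theory of matroid
intersection.

The standard framework that contains matroid intersection together with
non-bipartite matching is matroid parity. For matroids given by an oracle this
problem needs exponentially many queries \cite{JK82,Lov80b}, so one assumes a
linear representation. Lov\'asz \cite{Lov80a} then gave a min-max formula for the
maximum cardinality. For the weighted problem, Iwata and Kobayashi \cite{IK22}
designed a polynomial algorithm. Their optimality certificate refers to the
solution being certified, and it does not come from a system of valid
inequalities. To our knowledge, no counterpart of Edmonds' theorem on weighted
matchings \cite{Edm65} has been found, and the convex hull of the solutions has
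not been described. The relaxation of Vande Vate \cite{VV92} has served in its
place \cite{GP13,OS23}. Without a weighted formula, the duality of \cite{FM}
cannot be extended to parity even for a linear objective function.

The objective of this paper is to supply this formula. We show the following.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item A min-max formula with integral multipliers for weighted linear matroid
parity (Theorem~\ref{THweight}).
\item Its extension to represented valuated matroids (Theorem~\ref{THval}).
\item A linear description of the linear matroid parity polytope
(Theorem~\ref{THpoly}), and facets with exponentially large coefficients
(Theorem~\ref{THfacet}).
\item A Fenchel-type formula for separable convex functions under parity
constraints, and a dual characterization of decreasing minimality
(Theorem~\ref{THfenchel} and Corollary~\ref{COdecmin}).
\end{itemize}
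The new ingredient in the dual is the way a blossom acts. In Edmonds' theorem it
adds a constant to the edges that it contains. Here it transforms the potential
function, and the blossoms inside it act on the transformed potential.
Our results are structural, and we do not propose a new algorithm.

In Section~\ref{SCformula} we state the formulas and prove weak duality.
In Section~\ref{SCgeneric} we study a generic skew-symmetric form attached to the
problem. In Section~\ref{SCproof} three reduction steps are derived from it, and
the formulas are proved. Section~\ref{SCpoly} treats the polytope, and
Section~\ref{SCconvex} treats separable convex functions.
Appendix~\ref{SCsurvey} surveys related papers and records the ideas that we have
taken from them.

\subsection{Definition and notation}

\subsection*{Lines and matchings}

Let $W$ be a vector space of dimension $n$ over a field $\FF$. A {\bf line} is a
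two-dimensional subspace. Let $(\ell_e : e\in E)$ be a finite family of lines.
A set $M\subseteq E$ is a {\bf matching} if its lines span a subspace of dimension
$2|M|$. A matching that spans $W$ is a {\bf parity base}. For $w\in\ZZ^E$ we write
$w(M)=\sum_{e\in M}w(e)$.

\subsection*{Potentials}

A basis $v_1,\dots,v_n$ of $W$ and numbers $\pi(v_1),\dots,\pi(v_n)$ define a
{\bf potential} $\pi$ on $W$ by
\[
 \pi\Big(\sum_j\lambda_jv_j\Big)=\min\{\pi(v_j):\lambda_j\neq0\},
 \qquad \pi(0)=+\infty .
\]
Such a basis is called {\bf adapted} to $\pi$. The level sets
$\{v:\pi(v)\ge\theta\}$ form a flag of subspaces, so a potential is the same as a
weighted flag. For any subspace $U$ there is an adapted basis containing a basis
of $U$. The sum of $\pi$ over this basis of $U$ is denoted by $\hat\pi(U)$. It is
the maximum $\pi$-weight of a basis of $U$.

For a subspace $A$ and a number $z\ge0$ we define a potential $\pi[A,z]$ as
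follows. Take an adapted basis containing a basis of $A$, add $z/2$ to the values
of the basis vectors in $A$, and subtract $z/2$ from the values of the others.
The result is independent of the basis, since
\[
 \pi[A,z](v)=\min\Big\{\pi(v)+\frac z2,\ \max_{a\in A}\pi(v+a)-\frac z2\Big\}.
\]

\subsection*{Lattices and gauges}

Let $K$ be a field with a discrete valuation, written as a degree function
$\deg:K\to\ZZ\cup\{-\infty\}$. Thus $\deg ab=\deg a+\deg b$ and
$\deg(a+b)\le\max\{\deg a,\deg b\}$. Fix $t\in K$ with $\deg t=1$, and put
$R=\{a:\deg a\le0\}$ and $k=R/t^{-1}R$. The basic example is $K=\FF(t)$, for which
$k=\FF$.

Let $V=K^n$. A {\bf lattice} $L$ is the $R$-module generated by a basis of $V$.
For an element $\xi$ of the exterior algebra of $V$, let $\deg_L\xi$ be the
largest degree of a coordinate of $\xi$ in such a basis. It does not depend on the
basis, and $\deg_L(\xi\wedge\eta)\le\deg_L\xi+\deg_L\eta$. We denote by $[L':L]$
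the degree of the determinant of a basis of $L'$, expressed in a basis of $L$. For
$L'\supseteq L$ this is the length of $L'/L$. The dual lattice is
$L^*=\{\varphi\in V^*:\varphi(L)\subseteq R\}$.

The {\bf reduction} of $L$ is the $k$-space $\bar L=L/t^{-1}L$, and $\bar v$ is
the class of $v\in L$. The reduction $\bar U$ of a subspace $U\subseteq V$ is the
image of $L\cap U$. It has the same dimension as $U$.

A {\bf gauge} is a pair $\alpha=(L,c)$ of a lattice and a number
$c\in\frac12\ZZ$. We put $\alpha(\xi)=\deg_L\xi+jc$ for $\xi\in\bigwedge^jV$.
For a subspace $A\subseteq V$ and an integer $z\ge0$, let
\[
 \alpha[A,z]=\big(L+t^z(L\cap A),\ c+z/2\big).
\]

\section{Min-max formulas}
\label{SCformula}

In this section we state the two formulas and verify their easy direction.

\subsection{Weighted matroid parity}

A {\bf potential tree} $\cT$ consists of a rooted tree with root $0$, an
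integer-valued potential $\pi_0$, and, for each node $i\ne0$, a subspace
$A_i\subseteq W$ with a positive integer $z_i$. We call $(A_i,z_i)$ a
{\bf blossom}. The potential of a node $i$ with parent $p(i)$ is
$\pi_i=\pi_{p(i)}[A_i,z_i]$. We define
\begin{equation}\label{valdef}
 \val(\cT)=\hat\pi_0(W)+\sum_{i\ne0}z_i\left\lfloor\frac{\dim A_i}2\right\rfloor,
 \qquad
 c_\cT(e)=\max_i\ \hat\pi_i(\ell_e)\quad(e\in E),
\end{equation}
where the maximum is over all nodes, including the root. The values of each
$\pi_i$ lie all in $\ZZ$ or all in $\ZZ+\frac12$, so $c_\cT$ is an integer vector.

\begin{theorem}\label{THweight}
For every $w\in\ZZ^E$ we have
\begin{equation}\label{minmaxM}
 \max\{w(M): M\mbox{ is a matching}\}
 =\min\{\val(\cT): c_\cT\ge w,\ \pi_0\ge0\}.
\end{equation}
If a parity base exists, then
\begin{equation}\label{minmaxB}
 \max\{w(M): M\mbox{ is a parity base}\}=\min\{\val(\cT): c_\cT\ge w\}.
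\end{equation}
Each minimum is attained by a tree with at most $n|E|$ blossoms, all of odd
dimension.
\end{theorem}

The quantities in \eqref{valdef} are computed by Gaussian elimination, with a
polynomial number of field operations.

\begin{example}
Lov\'asz's formula \cite{Lov80a} expresses the maximum size of a matching as the
minimum of $\dim F+\sum_i\lfloor\dim(U_i/F)/2\rfloor$. Here $F\subseteq U_i$ are
subspaces such that each line meets $F$ non-trivially or lies in some $U_i$.
This dual is a potential tree of depth one. Let $\pi_0$ be $1$ on $F-\{0\}$ and
$0$ outside $F$, let $A_i$ be a complement of $F$ in $U_i$, and let $z_i=1$. Then
$\pi_i=1/2$ on $U_i-\{0\}$, and so $c_\cT\ge1$.
\end{example}

\subsection{Valuated matroid parity}

Let $\xi_e\in\bigwedge^2V$ $(e\in E)$ be nonzero decomposable bivectors, and let
$\ell_e\subseteq V$ be the line of $\xi_e$. Put $\xi_M=\bigwedge_{e\in M}\xi_e$,
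with $\xi_\emptyset=1$. Then $\xi_M\neq0$ precisely if $M$ is a matching. For a
parity base $M$, the number $\deg_{R^n}\xi_M$ is the degree of a determinant. It
is the value of $M$ in a represented valuated matroid \cite{DW92}, which is the
prototype of an M-concave function.

A {\bf gauge tree} consists of a rooted tree, a gauge $\alpha_0=(L_0,0)$ at the
root, and a blossom $(A_i,z_i)$ with $A_i\subseteq V$ at every other node. We put
$\alpha_i=\alpha_{p(i)}[A_i,z_i]$. The tree {\bf covers} $e\in E$ if
$\alpha_i(\xi_e)\le0$ for some node $i$.

\begin{theorem}\label{THval}
For every lattice $L$ we have
\begin{equation}\label{minmaxV}
 \max_{M\subseteq E}\ \deg_L\xi_M
 =\min\Big\{[L_0:L]+\sum_{i\neq0}z_i\left\lfloor\frac{\dim A_i}2\right\rfloor\Big\},
\end{equation}
where the minimum is over the gauge trees that cover all members of $E$ and
satisfy $L_0\supseteq L$. If a parity base exists, the same formula holds with $M$
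restricted to parity bases and with $L_0$ unrestricted. Each minimum is attained
by a tree with at most $n|E|$ blossoms, all of odd dimension.
\end{theorem}

The statement on parity bases follows from \eqref{minmaxV}. Replace $L$ by
$t^{-c}L$ for a large integer $c$. This adds $2c|M|$ to $\deg_L\xi_M$, so the
maximum is attained by a parity base. It adds $nc$ to $[L_0:L]$, and any given
$L_0$ contains $t^{-c}L$ when $c$ is large. In the same way \eqref{minmaxB}
follows from \eqref{minmaxM}, by adding $2c$ to $w$ and $c$ to $\pi_0$.

\subsection{Weak duality}

\begin{lemma}\label{LMweak}
In \eqref{minmaxV} we have $\max\le\min$.
\end{lemma}
\begin{proof}
Let $\alpha$ be a gauge and $\xi\in\bigwedge^jV$ with $j$ even. We claim that
\begin{equation}\label{evenineq}
 \alpha(\xi)\le\alpha[A,z](\xi)+z\lfloor\dim A/2\rfloor .
\end{equation}
Choose a basis of the lattice of $\alpha$ that contains a basis of $A$. Consider a
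coordinate of $\xi$ indexed by $j_1$ basis vectors in $A$ and $j_2$ basis vectors
outside $A$. Its contribution to $\alpha(\xi)$ exceeds its contribution to
$\alpha[A,z](\xi)$ by $z(j_1-j_2)/2$. The number $j_1-j_2$ is even and at most
$\dim A$, which proves \eqref{evenineq}.

Let $M$ be a matching, and assign each member of $M$ to a node that covers it.
Let $M_i$ consist of the members assigned to $i$ or to a descendant of $i$. Then
\[
 \alpha_i(\xi_{M_i})\le\sum_{h:\,p(h)=i}\alpha_i(\xi_{M_h})
 \le\sum_{h:\,p(h)=i}\big(\alpha_h(\xi_{M_h})+z_h\lfloor\dim A_h/2\rfloor\big).
\]
Hence $\deg_{L_0}\xi_M\le\sum_{i\ne0}z_i\lfloor\dim A_i/2\rfloor$. Finally,
$L_0\supseteq L$ implies $\deg_L\xi_M\le\deg_{L_0}\xi_M+[L_0:L]$, since $L_0$ has
a basis obtained from a basis of $L$ by multiplying its members by non-negative
powers of $t$.
\end{proof}

\section{The generic skew-symmetric form}
\label{SCgeneric}

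In this section we fix an {\bf instance} $(L,E)$, that is, a lattice $L$ and
bivectors $\xi_e$ $(e\in E)$. Its value is
$\omega=\omega_L(E)=\max_{M\subseteq E}\deg_L\xi_M\ge0$. We attach to it a lattice
$T$ and a subspace $H$, which control all the reduction steps.

\subsection{Normal form}

Let $x=(x_e:e\in E)$ be indeterminates. Extend $\deg$ to $K(x)$ by giving a
polynomial the largest degree of its coefficients. The residue field becomes
$k(x)$. We extend scalars to $K(x)$ and keep the letters $V$, $L$, $R$ and
$\bar L$. A vector or subspace of $\bar L$ is called {\bf constant} if it is
defined over $k$.

Let $\iota_\varphi$ denote contraction with $\varphi\in V^*$. For a bivector $\xi$
we write $\xi\varphi=\iota_\varphi\xi$ and $\xi(\varphi,\psi)=\psi(\xi\varphi)$.
Thus $(a\wedge b)\varphi=\varphi(a)b-\varphi(b)a$. Put
\[
 \Omega=\sum_{e\in E}x_e\xi_e,\qquad
 \Theta=\bigwedge_{e\in E}(1+x_e\xi_e)=\sum_{M\subseteq E}x^M\xi_M ,
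\]
where $x^M=\prod_{e\in M}x_e$. Then $\deg_L\Theta=\omega$ and
$\iota_\varphi\Theta=(\Omega\varphi)\wedge\Theta$. The coordinates of $\Theta$ in
any basis are the Pfaffians of the principal submatrices of $\Omega$. Hence any
expression of $\Omega$ as a sum of decomposable bivectors gives the same $\Theta$.

By the normal form of alternating matrices over a discrete valuation ring, there
are vectors $u_1,v_1,\dots,u_q,v_q$, forming part of a basis of $L$, such that
\begin{equation}\label{normal}
 \Omega=\sum_{j=1}^qt^{\sigma_j}u_j\wedge v_j,\qquad \sigma_1\ge\dots\ge\sigma_q .
\end{equation}
Let $m$ be the number of positive $\sigma_j$, and define
\[
 T=L+\Omega L^*,\qquad N=\{\varphi\in L^*:\Omega\varphi\in L\},\qquad
 H=\langle\bar u_1,\bar v_1,\dots,\bar u_m,\bar v_m\rangle\subseteq\bar L .
\]

For a lattice $Y\supseteq L$, let $\soc(Y)=(L\cap t^{-1}Y)/t^{-1}L\subseteq\bar L$.
Multiplication by $t$ identifies $\soc(Y)$ with the set of elements of $Y/L$ that
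are annihilated by $t^{-1}$. We shall use the following fact.
\begin{equation}\label{socfact}
 \mbox{If the sum $\textstyle\sum_j\soc(Y_j)$ is direct, then so is
 $\textstyle\sum_j(Y_j/L)$.}
\end{equation}
Indeed, a non-trivial relation can be multiplied by a power of $t^{-1}$ so that
all its terms are annihilated by $t^{-1}$ but not all of them vanish.

Let $\cM$ be the family of matchings $M$ with $|M|=m$ and $\deg_L\xi_M=\omega$.
We write $\bar M$ for the reduction of the subspace spanned by the lines of $M$.

\begin{lemma}\label{LMnormal}
{\rm (1)} $\omega=\sigma_1+\dots+\sigma_m=[T:L]/2$ and $H=\soc(T)$.

{\rm (2)} $N=T^*$, and the image of $N$ in the dual space of $\bar L$ is the
annihilator of $H$.

{\rm (3)} The constant vectors in $H$ are the members of
$\bigcap_{M\in\cM}\bar M$. The smallest constant subspace containing $H$ is
$\sum_{M\in\cM}\bar M$.
\end{lemma}
\begin{proof}
We have $\Theta=\bigwedge_j(1+t^{\sigma_j}u_j\wedge v_j)$. A basis of $T$ arises
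from the basis of $L$ by multiplying $u_j$ and $v_j$ by $t^{\sigma_j}$ for
$j\le m$. This gives (1) and (2).

Reduce the component of $t^{-\omega}\Theta$ in $\bigwedge^{2m}V$. The two
expressions for $\Theta$ give
\[
 \bar u_1\wedge\bar v_1\wedge\dots\wedge\bar u_m\wedge\bar v_m
 =\sum_{M\in\cM}x^M\,\overline{t^{-\omega}\xi_M}.
\]
The monomials $x^M$ are distinct. So a constant vector has zero wedge product with
the left-hand side precisely if it has zero wedge product with every term on the
right. The same holds for contraction with a constant covector. This proves (3).
\end{proof}

\begin{lemma}\label{LMkey}
$\xi_e(\varphi,\psi)\in R$ for all $e\in E$ and $\varphi,\psi\in N$.
\end{lemma}
\begin{proof}
For $\varphi\in N$, the operator
$D_\varphi\eta=\iota_\varphi\eta-(\Omega\varphi)\wedge\eta$ does not increase
$\deg_L$. From $\iota_\varphi\Theta=(\Omega\varphi)\wedge\Theta$ we get
$D_\varphi(\eta\wedge\Theta)=(\iota_\varphi\eta)\wedge\Theta$ for every $\eta$.
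Therefore
\[
 D_\psi D_\varphi(\xi_e\wedge\Theta)=\xi_e(\varphi,\psi)\,\Theta .
\]
Since $\xi_e\wedge\Theta=\sum_{M\not\ni e}x^M\xi_{M+e}$ has degree at most
$\omega=\deg_L\Theta$, we obtain $\deg\xi_e(\varphi,\psi)\le0$.
\end{proof}

\subsection{Critical instances}

The instance is called {\bf critical} if $H$ contains no nonzero constant vector.
A member $e$ of $E$ is {\bf positive} if $\deg_L\xi_e>0$. If $e$ is not positive,
then $\xi_eL^*\subseteq L$, so the deletion of $e$ changes none of $T$, $H$ and
$\omega$.

For the rest of this section, let the instance be critical and let every $e\in E$
be positive. Since $\bar\ell_e$ is constant, we can fix a vector
$a_e\in L\cap\ell_e$, defined over $K$, with $\bar a_e\notin H$. Put
\[
 G_e=H+\bar\ell_e,\qquad Y_e=L+\xi_eN .
\]

\begin{lemma}\label{LMline}
There is a $\varphi\in N$ with $\varphi(a_e)=1$. For every such $\varphi$, the
vector $b=\xi_e\varphi$ belongs to $T$ and satisfies $\xi_e=a_e\wedge b$ and
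\begin{equation}\label{congr}
 \xi_e\psi\equiv\psi(a_e)\,b\pmod L\qquad(\psi\in N).
\end{equation}
In particular $Y_e=L+Rb\subseteq T$. Moreover, $G_e=H+\langle\bar a_e\rangle$ has
dimension $2m+1$.
\end{lemma}
\begin{proof}
The covector $\varphi$ exists by Lemma~\ref{LMnormal}(2). Contracting the identity
$\xi_e\wedge a_e=0$ with $\varphi$ gives $\xi_e=a_e\wedge b$. By
Lemma~\ref{LMkey}, $\psi(b)\in R$ for every $\psi\in N=T^*$, so $b\in T$. Now
\eqref{congr} follows from $\xi_e\psi=\psi(a_e)b-\psi(b)a_e$.

Since $e$ is positive, $d=\deg_Lb\ge1$. The vector $t^{-d}b$ lies in
$L\cap t^{-1}T\cap\ell_e$ and has nonzero reduction. Hence
$\bar\ell_e\cap H\neq0$, which proves the last statement.
\end{proof}

We partition $E$ into {\bf classes}, putting $e$ and $f$ in the same class if
$G_e=G_f$. The next lemma describes the effect of changing a single variable.

\begin{lemma}\label{LMchange}
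Let $x_e$ be replaced by a new indeterminate $x_e'$, and let primes denote the
resulting objects, with scalars extended to $K(x,x_e')$. Then $G_e'=G_e$, and
$Y_f'=Y_f$ for every $f$ outside the class of $e$.
\end{lemma}
\begin{proof}
We have $\Omega'=\Omega+(x_e'-x_e)\xi_e$. By \eqref{congr}, every $\varphi\in N$
with $\varphi(a_e)=0$ belongs to $N'$. The reductions of these covectors form the
annihilator of $H+\langle\bar a_e\rangle=G_e$, and they vanish on $H'$. Hence
$H'\subseteq G_e$ and $G_e'\subseteq G_e$. The dimensions are equal, so
$G_e'=G_e$.

If $G_f\ne G_e$, then $\bar a_e$ and $\bar a_f$ are independent modulo $H$. The
map $\varphi\mapsto(\varphi(a_e),\varphi(a_f))$ from $N$ to $R^2$ is then
surjective modulo $t^{-1}$, and hence surjective. Take $\varphi\in N$ with
$\varphi(a_e)=0$ and $\varphi(a_f)=1$. It lies in $N\cap N'$. Applying
Lemma~\ref{LMline} to $\Omega$ and to $\Omega'$, we get
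$Y_f=L+R\,\xi_f\varphi=Y_f'$.
\end{proof}

For $Z\subseteq E$, we say that a subspace of $\bar L$ {\bf depends only on} $Z$
if its reduced echelon basis, with respect to a fixed constant basis, involves
only the variables $x_e$ with $e\in Z$. This property is preserved by sums and
intersections. The echelon basis is unique, so a subspace that is unchanged by the
substitution of $x_e'$ for $x_e$ depends only on $E-e$.

Let $E_1,\dots,E_r$ be the classes. Let $G^j$ be the common subspace $G_e$ for
$e\in E_j$, and let $Y^j=\sum_{e\in E_j}Y_e$. Lemma~\ref{LMchange} implies that
\begin{equation}\label{depend}
 G^j\mbox{ depends only on }E-E_j,\qquad \soc(Y^j)\mbox{ depends only on }E_j .
\end{equation}

\section{Proof of the min-max formulas}
\label{SCproof}

In this section we show that one of three reductions always applies. We then
assemble an optimal tree from them.

\subsection{Enlarging the lattice}

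\begin{proposition}\label{PRkernel}
Let $p\in L$ be defined over $K$, with $0\ne\bar p\in H$, and let $L'=L+R\,tp$.
Then $[L':L]=1$ and $\omega_{L'}(E)\le\omega_L(E)-1$.
\end{proposition}
\begin{proof}
Since $\bar p\in\soc(T)$, we have $tp\in T$. Hence $T'=L'+\Omega L'^*$ is
contained in $T$, and $2\omega_{L'}(E)=[T':L']\le[T:L]-1=2\omega_L(E)-1$. The
values are integers, so the claim follows.
\end{proof}

\subsection{Splitting into classes}

\begin{proposition}\label{PRsplit}
Let $(L,E)$ be critical, with all members positive and with classes
$E_1,\dots,E_r$. Then $\omega_L(E)=\sum_j\omega_L(E_j)$, and each $(L,E_j)$ is
critical.
\end{proposition}
\begin{proof}
We begin with an observation on subspaces $U\subseteq U'$ of $\bar L$.
\begin{equation}\label{coeff}
 \begin{array}{l}
 \mbox{If $U$ depends only on $Z$ and $U'$ depends only on $E-Z$,}\\
 \mbox{then $U$ lies in the span of the constant vectors of $U'$.}
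 \end{array}
\end{equation}
Indeed, $U$ is spanned by vectors that are polynomials in the variables of $Z$,
while $U'$ is defined by linear equations free of these variables. So each
coefficient of such a polynomial satisfies the equations.

Let $C_j$ be the span of the constant vectors of $G^j$, and put $D_j=C_j\cap H$.
For $e\in E_j$ we have $\bar a_e\in C_j-H$, so $D_j$ is a hyperplane of $C_j$. We
establish three properties.

(a) {\it $D_j$ depends only on $E_j$.} For $h\ne j$ and $e\in E_j$ we have
$\bar a_e\notin G^h$. Hence $D_j=C_j\cap G^h$, which depends only on $E-E_h$ by
\eqref{depend}. This holds for every $h\neq j$.

(b) {\it The sum $\sum_jD_j$ is direct.} The subspace
$J=C_j\cap\sum_{h\ne j}D_h$ depends only on $E-E_j$ by (a). It is contained in
$C_j\cap H=D_j$, which depends only on $E_j$. By \eqref{coeff}, $J$ lies in the
span of the constant vectors of $H$. Hence $J=0$.

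(c) {\it A subspace of $H$ that depends only on $E_j$ is contained in $D_j$.}
Such a subspace lies in $G^j$, and hence in $C_j$ by \eqref{depend} and
\eqref{coeff}.

Since $Y^j\subseteq T$, we have $\soc(Y^j)\subseteq H$. By \eqref{depend} and (c),
$\soc(Y^j)\subseteq D_j$. By (b) and \eqref{socfact}, the sum $\sum_j(Y^j/L)$ is
direct.

Let $\Omega_j=\sum_{e\in E_j}x_e\xi_e$, and let $T_j$, $N_j$ and $H_j$ belong to
the instance $(L,E_j)$. For $\varphi\in N$ we have $\Omega_j\varphi\in Y^j$ and
$\sum_j\Omega_j\varphi=\Omega\varphi\in L$. Directness gives
$\Omega_j\varphi\in L$ for each $j$. Thus $N\subseteq N_j$, and by duality
$T_j\subseteq T$. It follows that $H_j\subseteq H$, so $(L,E_j)$ is critical.

The subspace $H_j$ depends only on $E_j$, so $H_j\subseteq D_j$ by (c). By (b) and
\eqref{socfact} again, the sum $\sum_j(T_j/L)$ is direct. It equals $T/L$, because
$T\subseteq\sum_jT_j$ by definition. Comparing lengths and using
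Lemma~\ref{LMnormal}(1), we obtain $\omega_L(E)=\sum_j\omega_L(E_j)$.
\end{proof}

\subsection{Adding a blossom}

Suppose that $(L,E)$ is critical, that all members of $E$ are positive, and that
they form a single class. Then $\omega>0$ and so $m\geq1$. By \eqref{depend}, the
subspace $G=G^1$ is constant, of dimension $2m+1$. It contains $H$, which is not
constant. Hence Lemma~\ref{LMnormal}(3) gives
\begin{equation}\label{Gsum}
 G=\sum_{M\in\cM}\bar M .
\end{equation}
Let $A$ be any subspace defined over $K$ with $\bar A=G$, and put
\[
 L'=L+t(L\cap A)=\{v\in tL:\overline{t^{-1}v}\in G\}.
\]
Then $(L,0)[A,1]=(L',\frac12)$, and the value of this gauge on $\xi_M$ is
$\deg_{L'}(t^{|M|}\xi_M)$. We therefore consider the {\bf new instance}, which has
lattice $L'$ and bivectors $t\xi_e$, and we mark its objects by primes. The map
$v\mapsto t^{-1}v$ induces a linear map $\rho$ from $\bar L'$ onto $G$, defined
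over $k$.

\begin{proposition}\label{PRblossom}
The new instance is critical, $\omega'=\omega-m$, and $m'\le m$. If its members
are again positive and form a single class, then $\rho$ is injective on $G'$.
\end{proposition}
\begin{proof}
By \eqref{normal}, we can write
$\Omega=\sum_{j\le m}t^{\sigma_j}u_j\wedge v_j+\Omega_0$. Here $\deg_L\Omega_0\le0$,
and $\Omega_0$ involves only the remaining $n-2m$ basis vectors. After a change
among these vectors we may call them $y_0,y_1,\dots,y_s$, with
$G=H+\langle\bar y_0\rangle$. Then $L'$ has the basis
\[
 tu_1,\ tv_1,\ \dots,\ tu_m,\ tv_m,\ ty_0,\ y_1,\ \dots,\ y_s .
\]

We claim that $\deg_{L'}(t\Omega_0)\le0$. This is clear for the terms containing
$y_0$. For $g,h\ge1$, the coefficient of $y_g\wedge y_h$ in $\Omega_0$ is
$\Omega(\varphi,\psi)$, where $\varphi$ and $\psi$ are the members of the dual
basis of $L$ corresponding to $y_g$ and $y_h$. They belong to $N$, and their
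reductions vanish on $G$. So $\varphi(a_e)$ and $\psi(a_e)$ lie in $t^{-1}R$ for
every $e$. With $b\in T$ as in Lemma~\ref{LMline},
\[
 \xi_e(\varphi,\psi)=\varphi(a_e)\psi(b)-\varphi(b)\psi(a_e)\in t^{-1}R .
\]
Summing over $e$ with coefficients $x_e$ proves the claim.

Now $t\Omega=\sum_{j\le m}t^{\sigma_j-1}(tu_j)\wedge(tv_j)+t\Omega_0$. Hence
$\omega'=\sum_{j\le m}(\sigma_j-1)=\omega-m$, and $H'$ is spanned by the classes of
$tu_j$ and $tv_j$ with $\sigma_j\ge2$. Thus $m'\le m$, and $\rho$ maps $H'$
injectively into $H$. Since $\rho$ preserves constant vectors, the new instance is
critical.

For the last statement, take any $e\in E$. From $\bar\ell_e\subseteq G$ we get
$t(L\cap\ell_e)\subseteq L'$. So $\rho$ maps the reduction of $\ell_e$ in $\bar L'$
onto $\bar\ell_e$. Therefore $\rho(G')=\rho(H')+\bar\ell_e$. As
$\bar\ell_e\not\subseteq H$, this space has dimension at least $2m'+1=\dim G'$.
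\end{proof}

\subsection{Proof of Theorem \ref{THval}}

By Lemma~\ref{LMweak} it suffices to construct a covering tree whose value is at
most $\omega_L(E)$. Apply Proposition~\ref{PRkernel} as long as the instance is
not critical. We arrive at a lattice $L_0\supseteq L$ such that $(L_0,E)$ is
critical and
\[
 [L_0:L]+\omega_{L_0}(E)\le\omega_L(E).
\]

For a gauge $\alpha=(L',c)$ and $X\subseteq E$, we regard $(\alpha,X)$ as the
instance with lattice $L'$ and bivectors $t^{2c}\xi_e$ $(e\in X)$. Its value is
$\omega_\alpha(X)=\max_{M\subseteq X}\alpha(\xi_M)$. We show that, if $(\alpha,X)$
is critical, then $X$ is covered by a tree with gauge $\alpha$ at its root and
with $\sum z_i\lfloor\dim A_i/2\rfloor=\omega_\alpha(X)$. We use induction on
$|X|+\omega_\alpha(X)$, the case $X=\emptyset$ being trivial.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item If some $e\in X$ is not positive, then it is covered by the root. Delete it
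and apply induction.
\item If all members are positive and there are at least two classes, apply
induction to each class and identify the roots. The values add up by
Proposition~\ref{PRsplit}.
\item If all members are positive and there is one class, give the root a child
with blossom $(A,1)$, and apply induction to $(\alpha[A,1],X)$. The blossom costs
$m\ge1$, and the value drops by $m$ by Proposition~\ref{PRblossom}.
\end{itemize}
Taking $\alpha=(L_0,0)$ and $X=E$ proves \eqref{minmaxV}, with blossoms of odd
dimension.

It remains to bound the number of blossoms. Call a maximal sequence of consecutive
steps of the third kind with the same $X$ and the same $m$ a {\bf run}. The sets
$X$ that occur form a laminar family, so there are fewer than $2|E|$ of them. For a
fixed $X$, the number $m\le n/2$ never increases. Hence there are at most $n|E|$
runs. The inner nodes of a run have one child each and are not needed for
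covering. So it suffices to replace each run by a single blossom of the same cost.

Let $\Lambda_0,\Lambda_1,\dots$ be the lattices of a run, and let $A$ be the
subspace used in its $z$-th step. We prove by induction on $z$ that
\begin{equation}\label{run}
 \Lambda_j=\Lambda_0+t^j(\Lambda_0\cap A)\qquad(j=z-1,\ z).
\end{equation}
This is clear for $z=1$. Assume it for $z$. Let $A'$ be the subspace of the next
step, and let $p_1,\dots,p_{2m+1}$ be a basis of $\Lambda_z\cap A'$. By the last
statement of Proposition~\ref{PRblossom}, the vectors $t^{-1}p_h$ are congruent
modulo $t^{-1}\Lambda_{z-1}$ to a basis of
$\Lambda_{z-1}\cap A=t^{z-1}(\Lambda_0\cap A)$. Since
$\Lambda_{z-1}\subseteq t^{z-1}\Lambda_0$, the vectors $t^{-z}p_h$ lie in
$\Lambda_0$ and have independent reductions. They therefore form a basis of
$\Lambda_0\cap A'$. Thus $\Lambda_0+t^z(\Lambda_0\cap A')$ is contained in
$\Lambda_z$. Both lattices have index $(2m+1)z$ over $\Lambda_0$, so they are
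equal. Then
$\Lambda_{z+1}=\Lambda_z+t(\Lambda_z\cap A')=\Lambda_0+t^{z+1}(\Lambda_0\cap A')$,
which completes the induction.

By \eqref{run}, a run of length $z$ has the effect of the single blossom $(A,z)$,
where $A$ is its last subspace. Both cost $zm$. This proves
Theorem~\ref{THval}. \qed

\subsection{Proof of Theorem \ref{THweight}}

Take $K=\FF(t)$, $V=W\otimes K$, and let $L$ be generated by a basis of $W$. Let
$\xi_e$ be $t^{w(e)}$ times the wedge product of a basis of $\ell_e$ in $W$. Then
$\deg_L\xi_M=w(M)$ for every matching $M$.

Let $\pi$ be a potential with values in $\ZZ-c$, where $c\in\frac12\ZZ$, and with
adapted basis $v_1,\dots,v_n$. We associate with it the gauge $\alpha_\pi=(L_\pi,c)$,
where $L_\pi$ is generated by the vectors $t^{\pi(v_j)+c}v_j$. This lattice does
not depend on the adapted basis, and $\alpha_\pi$, as a function on the exterior
algebra, does not depend on the choice of $c$. Using an adapted basis that
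contains a basis of $\ell_e$ or of $A$, we see that
\[
 \alpha_\pi(\xi_e)=w(e)-\hat\pi(\ell_e),\qquad
 \alpha_\pi[A\otimes K,z]=\alpha_{\pi[A,z]} .
\]
For $c=0$ we have $[L_\pi:L]=\hat\pi(W)$, and $L_\pi\supseteq L$ precisely if
$\pi\ge0$. Thus a potential tree with $c_\cT\ge w$ and $\pi_0\ge0$ is a covering
gauge tree of the same value. This gives $\max\le\min$ in \eqref{minmaxM}.

For equality we check that the construction above can be carried out with gauges
of the form $\alpha_\pi$. The space $\bar L_\pi$ is graded: its part of degree
$\theta$ is the image of $t^{\theta+c}\{v\in W:\pi(v)\ge\theta\}$. For a subspace
$U\subseteq W$, the reduction of $U\otimes K$ is graded, as is seen from an adapted
basis containing a basis of $U$. Conversely, every graded subspace arises in this
way, by taking representatives of a homogeneous basis. In particular every
$\bar M$ is graded.

By Lemma~\ref{LMnormal}(3), the constant vectors of $H$ form a graded subspace. So
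in Proposition~\ref{PRkernel} we can choose $p=t^{\pi(v)}v$ with $v\in W$. The new
lattice then belongs to the potential obtained by raising $\pi(v)$ by one in an
adapted basis containing $v$. By \eqref{Gsum}, the subspace $G$ is graded as well.
So in Proposition~\ref{PRblossom} we can choose $A$ of the form $U\otimes K$. The
merging of runs uses only these subspaces. Hence the optimal gauge tree is a
potential tree. \qed

\begin{remark}
For matchings of a graph, the lines are spanned by pairs of unit vectors. Every
$\bar M$ is then a coordinate subspace, so the construction can be carried out
with a node potential $\pi_0$ and odd node sets $A_i$. For an edge $uv$ we have
$c_\cT(uv)\le\pi_0(u)+\pi_0(v)+\sum\{z_i:u,v\in A_i\}$. Thus \eqref{minmaxM}
contains the theorem of Edmonds \cite{Edm65}, with the integrality of the dual
proved by Cunningham and Marsh \cite{CM78}.
\end{remark}

\begin{remark}\label{RMbip}
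For matroid intersection, $W=W_1\oplus W_2$ and each line meets both summands.
Each $\bar M$ is then the sum of two parts of dimension $m$, and the vectors $p$
can be chosen in the summands. A subspace $G$ as in \eqref{Gsum} would have a part
of dimension exactly $m$. This part would lie in every $\bar M$, contradicting
criticality. Hence no blossom occurs, and the dual reduces to a pair of weighted
flags. This corresponds to the two potentials in the intersection formula of
\cite[Section 7.2]{FM}.
\end{remark}

\section{The matroid parity polytope}
\label{SCpoly}

In this section we describe the convex hull $P\subseteq\RR^E$ of the incidence
vectors of matchings. We then show that large coefficients cannot be avoided in
such a description.

\begin{theorem}\label{THpoly}
The polytope $P$ consists of the vectors $y\ge0$ satisfying
\begin{equation}\label{treeineq}
 \sum_{e\in E}c_\cT(e)\,y(e)\le\val(\cT)
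\end{equation}
for every potential tree $\cT$ with $\pi_0\ge0$. Moreover, every valid inequality
with integer coefficients follows from $y\geq0$ and a single inequality
\eqref{treeineq} whose tree has at most $n|E|$ blossoms.
\end{theorem}
\begin{proof}
Applying \eqref{minmaxM} to $w=c_\cT$ shows that \eqref{treeineq} is valid. If
$wy\le\gamma$ is valid and $w$ is integral, then \eqref{minmaxM} provides a tree
with $c_\cT\ge w$ and $\val(\cT)\le\gamma$. Since $P$ is a rational polytope, this
proves both statements.
\end{proof}

The matching polytope and the matroid intersection polytope are described by
inequalities with coefficients $0$ and $1$, apart from non-negativity. The
situation for parity is different.

\begin{theorem}\label{THfacet}
For every $h\ge1$ there is a family of $8h+5$ lines in a graphic matroid for which
$P$ has a facet whose coefficients include both $1$ and $2^h$.
\end{theorem}
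\begin{proof}
We work over ${\rm GF}(2)$, with unit vectors $a_i,b_i,c_i$ $(0\le i\le h)$ and
$u_i,v_i$ $(0\le i<h)$. For each $i\le h$ and each of the five vectors
\[
 a_i,\quad b_i,\quad c_i,\quad a_i+b_i,\quad a_i+c_i
\]
we take a {\it filler} of weight $2^i$. This is the line spanned by the vector and
a further unit vector used nowhere else. For each $i<h$ we take three more lines,
\[
 f_i=\langle a_i,\,u_i+b_i\rangle,\qquad g_i=\langle v_i,\,u_i\rangle,\qquad
 k_i=\langle v_i,\,a_i+c_{i+1}\rangle,
\]
of weights $2^{i+1}$, $2^i$ and $2^{i+1}$, respectively. Each listed vector has at
most two nonzero coordinates, so the matroid is graphic. Let $w$ be the weight
vector.

Let $\pi_0$ be $2^i$ on $a_i,b_i,c_i$ and zero on the other unit vectors. It
covers the fillers. For each $i<h$, give the root a child with blossom
$(\langle a_i,u_i,v_i\rangle,2^i)$. The potential of this child is $2^{i-1}$ on
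$u_i,v_i,b_i$, and $3\cdot2^{i-1}$ on $a_i,c_{i+1}$. So it covers $f_i$, $g_i$ and
$k_i$. Thus $wy\le\gamma$ is valid for
$\gamma=3\sum_{i\le h}2^i+\sum_{i<h}2^i$.

Let $M_0$ consist of all $g_i$ and the fillers of all $a_i,b_i,c_i$. It is a
matching of weight $\gamma$. Further matchings of weight $\gamma$ arise from $M_0$
in the following ways, where a filler is named by its vector.
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item Replace $a_i$ or $b_i$ by $a_i+b_i$, or replace $a_i$ or $c_i$ by $a_i+c_i$.
\item Replace $g_i$ and $a_i$ by $f_i$, or by $k_i$.
\item Replace $a_i$ and $b_i$ by $f_i$.
\item Replace $g_i$, $a_i$ and $c_{i+1}$ by $f_i$ and $k_i$.
\end{enumerate}
Let $w'$ be any weight vector that is constant on these matchings and $M_0$. By
item~1, the five fillers with index $i$ have a common weight $\eta_i$. Items 2
and~3 give $w'(f_i)=w'(k_i)=2\eta_i$ and $w'(g_i)=\eta_i$. Item~4 then gives
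$\eta_{i+1}=2\eta_i$. Hence $w'$ is a multiple of $w$. Since $P$ contains $0$ and
all unit vectors, it is full-dimensional, and $wy\le\gamma$ defines a facet.
\end{proof}

\section{Separable convex functions and decreasing minimality}
\label{SCconvex}

In this section we return to the setting of \cite{FM}. Let $S$ be a finite set,
and let $U_s$ and $U_s'$ $(s\in S)$ be subspaces of $W$. They represent a
polymatroid on two copies of $S$. We consider its integral bases in which the two
copies agree. Thus $Q$ is the set of vectors $y\in\ZZ_+^S$ with
$2\sum_sy(s)=n$ and
\[
 \sum_{s\in X}y(s)+\sum_{s\in X'}y(s)\le
 \dim\Big(\sum_{s\in X}U_s+\sum_{s\in X'}U_s'\Big)\qquad(X,X'\subseteq S).
\]
We assume that $Q\neq\emptyset$. There are three basic cases.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item If the $U_s$ and the $U_s'$ span complementary subspaces, then $Q$ is the
intersection of two linearly represented M-convex sets.
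\item If $U_s'=U_s$, then $2Q$ is the set of even members of a linearly
represented M-convex set.
\item If $S$ is the edge set of a graph, $W=\bigoplus_v\FF^{b(v)}$, and
$U_s,U_s'$ are the summands at the ends of $s$, then $Q$ is the set of perfect
$b$-matchings.
\end{itemize}

We may assume that $U_s$ and $U_s'$ are nonzero and $\dim(U_s+U_s')\ge2$, since
otherwise $y(s)=0$ throughout $Q$. For $s\in S$ and $1\le j\le n/2$, let the line
$(s,j)$ be spanned by a generic vector of $U_s$ and a generic vector of $U_s'$,
over a purely transcendental extension of $\FF$. By Rado's theorem \cite{Rado},
generic vectors of given subspaces are independent precisely if any $g$ of these
subspaces span a space of dimension at least $g$. Hence a set of lines is a parity
base precisely if the vector counting its lines for each $s$ belongs to $Q$.
Potential trees below refer to these lines.

Let $\varphi_s:\{0,1,\dots,n/2\}\to\ZZ$ be discrete convex, and put
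$\Phi(y)=\sum_s\varphi_s(y(s))$. For a sequence
$\lambda=(\lambda_1,\dots,\lambda_{n/2})$ define
\[
 \psi_s(\lambda)=\max_{0\le g\le n/2}\{\lambda_1+\dots+\lambda_g-\varphi_s(g)\}.
\]
For a constant sequence this is the usual conjugate of $\varphi_s$.

\begin{theorem}\label{THfenchel}
With $\lambda^\cT_s=(-c_\cT(s,1),\dots,-c_\cT(s,n/2))$, we have
\[
 \min\{\Phi(y):y\in Q\}
 =\max_\cT\Big\{-\val(\cT)-\sum_{s\in S}\psi_s(\lambda_s^\cT)\Big\}.
\]
\end{theorem}
\begin{proof}
For $y\in Q$, the lines $(s,j)$ with $j\le y(s)$ form a parity base. Its
$c_\cT$-weight is at most $\val(\cT)$ by \eqref{minmaxB}. Therefore
\[
 \Phi(y)+\sum_s\psi_s(\lambda_s^\cT)\ge-\sum_s\sum_{j\le y(s)}c_\cT(s,j)
 \ge-\val(\cT).
\]

For equality, put $w(s,j)=\varphi_s(j-1)-\varphi_s(j)$. This is non-increasing in
$j$, so the maximum weight of a parity base is $\Phi(0)-\min_Q\Phi$. By
\eqref{minmaxB}, some tree of this value satisfies $c_\cT\ge w$. For this tree
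$\psi_s(\lambda_s^\cT)=-\varphi_s(0)$ for every $s$, and equality follows.
\end{proof}

\begin{corollary}\label{COdecmin}
{\rm (1)} For the square-sum we have
\[
 \min\Big\{\sum_{s\in S}y(s)^2:y\in Q\Big\}
 =\max\{-\val(\cT): c_\cT(s,j)\ge1-2j\mbox{ for all }s,j\}.
\]

{\rm (2)} Let $d=|S|\ge2$. A member $y$ of $Q$ is decreasingly minimal if and only
if there is a potential tree with $c_\cT(s,j)\ge d^{j-1}-d^j$ for all $s,j$ and
$\val(\cT)=\sum_s(1-d^{y(s)})$.
\end{corollary}
\begin{proof}
Apply \eqref{minmaxB} to the weights in the preceding proof, with
$\varphi_s(g)=g^2$ in (1) and $\varphi_s(g)=d^g$ in (2). For (2) we use the fact
\cite[Section 3.1]{FM} that the decreasingly minimal members of any subset of
$\ZZ^S$ are exactly the minimizers of $\sum_sd^{y(s)}$.
\end{proof}

\appendix

\section{Survey of related papers}
\label{SCsurvey}

\subsubsection*{Edmonds (1965), Cunningham--Marsh (1978), Schrijver (1983)}
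These papers \cite{Edm65,CM78,Sch83} describe the matching polytope and prove the
integrality of its dual. Our induction follows the pattern of Schrijver's short
proof. There one either lowers the weights at a node covered by all optimal
matchings, or lowers them on an odd component. Propositions~\ref{PRkernel}
and~\ref{PRblossom} are the counterparts of these two steps.

\subsubsection*{Lov\'asz (1979, 1980)}
The generic skew-symmetric form is due to Lov\'asz \cite{Lov79}, and its use with
weights in the exponents appears in Camerini--Galbiati--Maffioli \cite{CGM92}.
The proof of the cardinality formula \cite{Lov80a,Lov80b} projects from a point
spanned by all maximum matchings, and otherwise decomposes the lines into
components. Our notion of a critical instance and Proposition~\ref{PRsplit} are
valuated versions of these ideas. The argument by a change of one variable takes
the place of his analysis of double circuits.

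\subsubsection*{Vande Vate (1992), Gijswijt--Pap (2013)}
The fractional matroid matching polytope \cite{VV92} is defined by
$y\geq0$ and $\sum_e\dim(F\cap\ell_e)\,y(e)\le\dim F$ for all subspaces $F$.
These inequalities correspond to potential trees without blossoms. Weighted
optimization over this relaxation is treated in \cite{GP13}.

\subsubsection*{Murota (1995), Hirai (2019)}
Murota's combinatorial relaxation \cite{Mur95} bounds the degree of a determinant
through row and column transformations. Hirai \cite{Hir19} expressed the degree of
a non-commutative determinant as an optimization over lattices, and we take from
that work the use of lattices as dual variables. For rank-two skew-symmetric
coefficients, the non-commutative problem corresponds to the fractional relaxation
\cite{OS23,HIOS}. Theorem~\ref{THval} concerns the ordinary Pfaffian, and the
blossoms account for the difference.

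\subsubsection*{Iwata--Kobayashi (2017), Pap (2013)}
Iwata and Kobayashi \cite{IK22} solve the weighted problem with $O(n^3|E|)$
arithmetic operations. Their algorithm is primal-dual and uses a laminar family
of blossoms on an enlarged ground set. Dual feasibility is stated in terms of the
fundamental circuits of the current base, and optimality is proved through the
degree of a Pfaffian. Pap \cite{Pap13} announced an independent algorithm, with
whose details we have not been able to compare ours. A recent account of the
algorithmic results is given by Hamada and Iwata \cite{HI26}.

\end{document}
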